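\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\bX}{\mathbf X}
\newcommand{\hX}{\widehat X}
\newcommand{\hB}{\widehat B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
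\newtheorem{theorem}[definition]{Theorem}

\title[Second derivatives of convex functions]{Second derivatives of convex functions on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the second order horizontal derivatives of a convex function with respect to H\"ormander vector fields are measures, with no restriction on the step. As a consequence, Aleksandrov's theorem holds in all Carnot groups and for all H\"ormander systems. The main tools are a uniform nilpotent approximation along anisotropic rescalings and an $L^p$ estimate for the commutators.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Convex functions connect several parts of sub-Riemannian analysis, among them fully nonlinear subelliptic equations, optimal control and the theory of functions of bounded variation. Their first order regularity is well understood. Much less is known about their second derivatives, even in Carnot groups.

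In Euclidean space the theory goes back to H. Busemann and W. Feller \cite{BF} and to A. D. Aleksandrov \cite{Al}, who proved that a convex function has a second order Taylor expansion at almost every point. Yu. G. Reshetnyak \cite{Re} later derived this theorem from a distributional fact: the Hessian of a convex function is a measure.

Convexity in Carnot groups was introduced in \cite{DGN,LMS}, and it was extended to general vector fields in \cite{BD}. Lipschitz estimates were obtained in \cite{BR,DGN,LMS,Ma} and, for all H\"ormander systems, in \cite{MS16}. L. Ambrosio and V. Magnani \cite{AM} proved that a function on a Carnot group has a second order expansion in the integral sense almost everywhere, provided that all the derivatives $X_iX_ju$ are measures. However, convexity only gives a sign to the \emph{symmetrized} derivatives $(X_iX_j+X_jX_i)u$. Two questions arise: whether the commutators $[X_i,X_j]u$ of a convex function are measures, and whether Aleksandrov's theorem holds.

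Both have a positive answer in step two. This is due to C. Guti\'errez and A. Montanari \cite{GM} and to N. Garofalo and F. Tournier \cite{GT} in Heisenberg groups, and to D. Danielli, N. Garofalo, D.-M. Nhieu and F. Tournier \cite{DGNT} in groups of step two. See also \cite{Ma}, and the work of N. Trudinger \cite{Tr} on step two vector fields. There the commutators belong to $L^2_{\rm loc}$, because a suitable sum of their squares and of the second elementary symmetric function of the Hessian is a divergence. Brackets of length three destroy this identity. To the best of our knowledge, both questions have remained open for groups of step at least three; see \cite{MS14} for the background.

Our aim is to answer them for an arbitrary system $\bX=(X_1,\dots,X_m)$ of smooth vector fields satisfying H\"ormander's condition on an open set $\Omega\subset\R^n$. No equiregularity is assumed. The statements are local, so they also apply on manifolds. A function is \emph{$\bX$-convex} if it is locally bounded from above and convex along the integral curves of all combinations of the $X_i$ with constant coefficients. Our main result is the following.

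\begin{theorem}[Integrability of the commutators]\label{th:main}
Let $\Omega'\Subset\Omega''\Subset\Omega$ be open sets. There exist $p>1$ and $C>0$ such that, for every $\bX$-convex function $u$ on $\Omega$ and all $i,j$, the distribution $[X_i,X_j]u$ belongs to $L^p(\Omega')$ and
\[
\|[X_i,X_j]u\|_{L^p(\Omega')}\le C\sup_{\Omega''}|u|.
\]
In particular, all the distributions $X_iX_ju$ are Radon measures on $\Omega$.
\end{theorem}

To treat vector fields beyond Carnot groups, we use the idea of S. Don and V. Magnani \cite{DM} of blowing up the manifold together with the object under study, uniformly with respect to a moving center. They use it to compute the spherical measure of hypersurfaces. We let the \emph{shape} of the blow-up move as well. After lifting, the vector fields are free up to some step $s$, and we rescale them by a matrix $A$ in place of a number.

\begin{theorem}[Anisotropic uniform nilpotent approximation]\label{th:approxIntro}
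Let $\bX$ be free up to step $s$. In the exponential coordinates centered at $q$ and rescaled by $A\in GL(m,\R)$, the frame $(\sum_jA_{ji}X_j)_i$ converges smoothly to the frame of the free nilpotent group as
\[
\kappa(A)=\|A\|^{s+1}\|A^{-1}\|^s\to0 .
\]
The error is of order $\kappa(A)$, locally uniformly in $q$ and together with all its derivatives with respect to $q$.
\end{theorem}

The precise statement is Theorem~\ref{th:approx}. Its proof is a short consequence of the approximation theorem of L. P. Rothschild and E. M. Stein \cite{RS}. What matters for us is that it allows arbitrarily eccentric rescalings, provided that they are small enough.

In each of these blow-ups we write the commutators as singular integrals of the symmetrized Hessian (Section~\ref{sec:rep}). This only gives a weak $L^1$ bound, so the difficulty lies in the small balls where the Hessian is large. We show that, at a suitable stopping level, the average of the Hessian on these balls is almost of rank one (Theorem~\ref{th:conc}). We then cover each of them by balls that are thin in the dominant direction. This multiplies the commutators by at least a small number $a$, but the dominant part of the Hessian by $a^2$. The resulting gain closes an induction on scales.

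Three further ideas come from other sources. The use of positivity to improve a weak type estimate, in Proposition~\ref{prop:ell}, is due to G. De Philippis and F. Rindler \cite{DR}; see \cite{DGMV} for the rank-one theorem in Carnot groups. Iteration over affinely renormalized sets is familiar from the Monge--Amp\`ere equation \cite{DFS}. Lemma~\ref{lem:alg} uses a standard argument on integrable representations \cite[Chapter~3]{Ka}, and a version for real vector fields appears in \cite{ALD}.

Once Theorem~\ref{th:main} is available, a second order blow-up in the spirit of \cite{AM,GM,Ma} yields the pointwise result. We denote by $d$ the sub-Riemannian distance.

\begin{theorem}[Aleksandrov's theorem]\label{th:alex}
Let $u$ be $\bX$-convex on $\Omega$, and let $a_{ij}$ be the density of the absolutely continuous part of $X_iX_ju$. For almost every $x\in\Omega$ there exists a polynomial $\Pi_x$ such that $X_i\Pi_x(x)=X_iu(x)$, $X_iX_j\Pi_x(x)=a_{ij}(x)$ and
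\[
u(y)=\Pi_x(y)+o\big(d(x,y)^2\big)\qquad\text{as }y\to x.
\]
\end{theorem}

In a Carnot group, $\Pi_x$ can be replaced by its Taylor polynomial of homogeneous degree two at $x$, and we obtain the usual form of the statement. We do not determine the best exponent in Theorem~\ref{th:main}. Our $p$ is close to one, so in step two the known $L^2$ estimate is stronger.

\section{Basic notions and known results}

We may assume that $m\ge2$. The symbols $|\cdot|$ and $\|\cdot\|$ denote the Hilbert--Schmidt and the operator norm of a matrix, and $c:P=\sum c_{ij}P_{ij}$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ when also $b\lesssim a$.

\subsection{Convex functions}
For $v\in\R^m$ we set $X_v=\sum v_iX_i$. We also define
\[
Xu=(X_iu)_i,\qquad Hu=\Big(\frac{X_iX_ju+X_jX_iu}2\Big)_{ij},\qquad Zu=([X_i,X_j]u)_{ij}.
\]
Thus $Hu(v,v)=X_v^2u$. Metric balls $B(x,r)$ are open.

\begin{theorem}[\cite{MS16}]\label{th:MS}
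For each compact set $K\subset\Omega$ there exist $C,R>0$ such that, for every $\bX$-convex $u$, $x\in K$, $0<r<R$ and $y,z\in B(x,r)$,
\[
|u(y)|\le C\fint_{B(x,2r)}|u|,\qquad |u(y)-u(z)|\le C\,\frac{d(y,z)}r\fint_{B(x,2r)}|u|.
\]
\end{theorem}

Hence a convex function is continuous and $Xu\in L^\infty_{\rm loc}$. Second differences along the flow of $X_v$ show that $X_v^2u\ge0$ as a distribution, so $Hu$ is a measure with values in the nonnegative matrices. A smooth function is convex exactly when $Hu\ge0$.

Lebesgue measure is locally doubling for $d$, by \cite{NSW}. For small balls we have the Poincar\'e inequality
\begin{equation}\label{eq:poinc}
\int_{B(x,r)}|f-f_{B(x,r)}|\le Cr\,|Xf|(B(x,2r))
\end{equation}
whenever $f\in L^1_{\rm loc}$ and $Xf$ is a measure; see \cite{Je} and the approximation theorem of \cite{FSSC}.

\subsection{Free frames and exponential coordinates}\label{ss:free}
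Let $\g=V_1\oplus\dots\oplus V_s$, with $V_1=\R^m$ and $s\ge2$, be the free nilpotent Lie algebra. We identify it with the corresponding Carnot group. We denote by $Q$ its homogeneous dimension, by $\delta_r$ its dilations, by $\hX_i$ the left invariant generators, and by $\hB(r)$ the metric ball centered at the origin.

Each $A\in GL(m,\R)$ extends to a graded automorphism $\Phi_A$ of $\g$. We give $V_j$ the scalar product inherited from $(\R^m)^{\otimes j}$, and we declare the layers orthogonal. Then $\Phi_O$ is orthogonal for $O\in O(m)$, and
\[
\|\Phi_A\|\le\|A\|,\qquad \|\Phi_A^{-1}\|\le\|A^{-1}\|^s\qquad\text{if }\|A\|\le1 .
\]
Each $\xi\in\g$ is a Lie polynomial of degree at most $s$, and so it defines a vector field $X_\xi$. The frame $\bX$ is \emph{free} if $\xi\mapsto X_\xi(q)$ is an isomorphism onto the tangent space at every $q$. In this case the exponential coordinates of the first kind are
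\[
F_q(\xi)=\exp(X_\xi)(q),\qquad \Theta_q=F_q^{-1},\qquad\text{and}\quad\Theta_x(y)=-\Theta_y(x).
\]

\begin{theorem}[{\cite[Theorems 4 and 5]{RS}}]\label{th:RS}
\begin{enumerate}
\item[(i)] If the brackets of length at most $s$ span the tangent space at $x_0$, there are vector fields $\widetilde X_i=X_i+\sum_l\lambda_{il}(x,t)\partial_{t_l}$ forming a free frame near $(x_0,0)$.
\item[(ii)] If $\bX$ is free, then $F_q^*X_v=\hX_v+R^q_v$, where $R_v^q(\xi)$ is smooth in $(q,\xi)$. The Taylor series at $\xi=0$ of its $V_j$-component contains only monomials of homogeneous degree at least $j$.
\end{enumerate}
\end{theorem}

From Section~\ref{sec:approx} to Section~\ref{ss:apriori}, $\bX$ is a free frame on an open subset $M$ of a Euclidean space. We fix small open sets $D\Subset D'\Subset M$ on which these coordinates are uniformly defined. Constants may depend on these data.

\subsection{Singular integrals and dyadic cubes}\label{ss:CZ}
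Consider a metric space with a measure $\m$ such that $\m(B(x,t))\approx t^Q$ for $t\le100$, in the region under consideration. Set $t_j=2^{-j}$. A sequence of integral operators $(T_j)_{j\ge0}$ is \emph{standard} if the kernel of $T_j$ vanishes for $d(x,y)\ge t_j$, is bounded by $Ct_j^{-Q}$, is $Ct_j^{-Q-1}$-Lipschitz in each variable, and
\[
|T_j1|+|T_j^*1|\le Ct_j .
\]
We denote by $\cM$ the uncentered maximal operator over balls of radius at most $10$.

\begin{proposition}\label{prop:CZ}
If $(T_j)$ is standard, then $T=\sum T_j$ converges strongly on $L^2$ and the following statements hold.
\begin{enumerate}
\item[(i)] For every $\alpha\ge1$, both $T$ and
\[
T_\sharp f(x)=\sup\Big\{\Big|\sum_{j<J}T_jf(y)\Big|:\ J\ge0,\ d(x,y)<\min\{\alpha t_J,4\}\Big\}
\]
are of weak type $(1,1)$.
\item[(ii)] If $b$ has zero mean and vanishes outside $B(z,\rho)$, then for $\lambda\ge2$ the integral of $|Tb|$ outside $B(z,\lambda\rho)$ is at most $C\|b\|_1/\lambda$.
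\item[(iii)] If $\chi$ is bounded and Lipschitz, then $T^*\chi$ is bounded and $1/2$-H\"older.
\end{enumerate}
The bounds depend only on the constants in the hypotheses.
\end{proposition}

\begin{proof}
We have $\|T_j^*T_l\|+\|T_jT_l^*\|\lesssim2^{-|j-l|}$, so the Cotlar--Stein lemma applies. The kernel of $T$ is a Calder\'on--Zygmund kernel. Hence $T$ and its maximal truncation $T_*$ are of weak type $(1,1)$; see \cite{CW} and \cite[Chapter~I]{St}. The kernel bounds give $T_\sharp f\le T_*f+C\cM f$, proving (i). In (ii) only the terms with $t_j\ge(\lambda-1)\rho$ contribute, and $\|T_jb\|_1\lesssim\|b\|_1\rho/t_j$. Finally, $T_j^*\chi$ is bounded by $Ct_j$ and is $C/t_j$-Lipschitz, which gives (iii).
\end{proof}

We also need the adjacent dyadic systems of \cite[Theorem~4.1]{HK}. A geometrically doubling metric space has finitely many systems of dyadic cubes, each consisting of nested Borel partitions, with the following properties. The cubes of generation $j$ have diameter at most $C\gamma^j$ and contain a ball of radius $\gamma^j/C$, where $0<\gamma<1$. Every ball $B(x,5r)$ lies in a cube, from one of the systems, which is contained in $B(x,C_0r)$. The number of systems and the constants $C$, $\gamma$ and $C_0\ge10$ depend only on the doubling constant.

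\section{Uniform nilpotent approximation along anisotropic rescalings}\label{sec:approx}

For $A\in GL(m,\R)$ we define the frame $X^A_v=X_{Av}$. We denote its distance and its balls by $d_A$ and $B_A$. The corresponding derivatives are
\[
X^Au=A^TXu,\qquad H^Au=A^T(Hu)A,\qquad Z^Au=A^T(Zu)A .
\]
We set
\[
F_{q,A}=F_q\circ\Phi_A,\qquad X^{q,A}_v=F_{q,A}^*X^A_v,\qquad \m_A=|\det\Phi_A|^{-1}\,dx .
\]
The number $\kappa(A)=\|A\|^{s+1}\|A^{-1}\|^s$ is submultiplicative, and it is unchanged by orthogonal factors. Moreover,
\begin{equation}\label{eq:kappa}
\kappa(tA)=t\kappa(A),\qquad \|A\|\le\|A\|^2\|A^{-1}\|\le\kappa(A).
\end{equation}

\begin{theorem}[Anisotropic uniform nilpotent approximation]\label{th:approx}
There exists $\kappa_0\in(0,1)$ such that the following statements hold for $q\in D'$ and $\kappa(A)\le\kappa_0$.
\begin{enumerate}
\item[(i)] For every $k$, the derivatives of order at most $k$ in $(q,\xi)$ of $X_i^{q,A}(\xi)-\hX_i(\xi)$ are bounded by $C_k\kappa(A)$ for $\xi\in\hB(4)$.
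\item[(ii)] For $0<t\le100$ we have
\[
F_{q,A}(\hB(t/2))\subset B_A(q,t)\subset F_{q,A}(\hB(2t)),\qquad \m_A(B_A(q,t))\approx t^Q ,
\]
with constants independent of $q$ and $A$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $A=rA'$ with $r=\|A\|$. Since $\Phi_A^*\hX_{Av}=\hX_v$, Theorem~\ref{th:RS} gives
\[
X_v^{q,A}-\hX_v=r\,\Phi_{A'}^*\big(\delta_r^*R^q_{A'v}\big).
\]
The $V_j$-component of $\delta_r^*R^q_w$ is $r^{-j}$ times the $V_j$-component of $R^q_w(\delta_r\xi)$. By Taylor's formula it is bounded, with all its derivatives in $(q,\xi)$, uniformly in $r$ and in $|w|\le1$. The map $\Phi_{A'}$ is a contraction and sends $\hB(4)$ into itself, while $\|\Phi_{A'}^{-1}\|\le\|A'^{-1}\|^s$. As $r\|A'^{-1}\|^s=\kappa(A)$, claim (i) follows.

For (ii), we replace $A$ by $tA$ and reduce $\kappa_0$, so that it suffices to consider $t=1$. By (i) and Gronwall's lemma, the trajectories of $X^{q,A}$ issuing from $0$, with controls bounded by one, stay close up to time one to the trajectories of $\hX$ with the same controls. This proves the second inclusion. For the first one, we use that smooth convergence of H\"ormander frames implies locally uniform convergence of their distances \cite[Theorem~4.1]{DM}. Together with (i) and a dilation, this shows that the distance of $X^{q,A}$ converges uniformly on $\hB(1/2)$ to that of $\hX$ as $\kappa(A)\to0$. The volume estimate follows, since the Jacobian of $F_q$ is bounded above and below.
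\end{proof}

From now on all rescalings satisfy $\kappa(A)\le\kappa_0$. Given a smooth function $\omega(x,\xi)$ supported in $\xi\in\hB(1/2)$, we define
\[
S^\omega_Af(x)=\int_\g f(F_{x,A}(\xi))\,\omega(x,\xi)\,d\xi .
\]
We only use these operators at points $x\in D$. When we regard them as global operators, we multiply $\omega$ by a fixed function in $C_c^\infty(D')$ equal to one on $D$.

\begin{lemma}\label{lem:kernel}
Let $\omega$ range in a bounded subset of $C^1$. The kernel of $S_A^\omega$ with respect to $\m_A$ vanishes for $d_A(x,y)\ge1$. It is bounded, and $d_A$-Lipschitz in each variable, uniformly in $A$. Moreover,
\[
S_A^\omega1(x)=\int\omega(x,\xi)\,d\xi,\qquad (S_A^\omega)^*1(y)=\int\omega(y,\xi)\,d\xi+O(\|A\|).
\]
\end{lemma}

\begin{proof}
The kernel is $\omega(x,\Phi_A^{-1}\Theta_x(y))\,|\det D\Theta_x(y)|$. By Theorem~\ref{th:approx}, the derivatives of $\Phi_A^{-1}\Theta_x(y)$ along $X_i^A$ in the variable $y$ are bounded on its support. The same holds in the variable $x$, since $\Theta_x(y)=-\Theta_y(x)$. To compute the adjoint, we substitute $x=F_{y,A}(-\xi)$. Then $|x-y|\lesssim\|A\|$, and the product of the two Jacobians is $1+O(\|A\|)$.
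\end{proof}

\section{Representation of the second derivatives}\label{sec:rep}

We start with an algebraic fact. Let $U$ be the graded enveloping algebra of $\g\otimes\C$, viewed as the algebra of left invariant differential operators.

\begin{lemma}\label{lem:alg}
There exists $\nu=\nu(m,s)\ge1$ such that, for every basis $w_1,\dots,w_m$ of $V_1\otimes\C$, the left ideal $\mathcal I=\sum_iUw_i^2$ contains all homogeneous elements of degree at least $\nu$.
\end{lemma}

\begin{proof}
Since $GL(m,\C)$ acts by graded automorphisms, it suffices to consider one basis. As $\mathcal I$ is graded, we only need to prove that the module $U/\mathcal I$ is finite dimensional.

Each $\ad w_i$ is locally nilpotent on $U$, and $w_i^2$ annihilates the generator of $U/\mathcal I$. Hence $w_i$ acts locally nilpotently on $U/\mathcal I$. If $\xi\in\g\otimes\C$ acts locally nilpotently, then so does $e^{t\ad w_i}\xi$, which acts as $e^{tw_i}\xi e^{-tw_i}$. The span of the elements acting locally nilpotently is therefore invariant under every $\ad w_i$. It contains the generators, so it equals $\g\otimes\C$. We choose a basis made of such elements, and the Poincar\'e--Birkhoff--Witt theorem concludes the proof.
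\end{proof}

We fix a Euclidean ball $E\subset\g$ centered at $0$, lying in a cube contained in $\hB(1/2)$. We also fix a radial function $\ph\in C_c^\infty(E)$ such that $\int\Pi\ph=\Pi(0)$ for all polynomials $\Pi$ of ordinary degree less than $\nu$. We write $S_A=S_A^\ph$. Notice that $S_{AO}=S_A$ for $O\in O(m)$.

\begin{proposition}\label{prop:rep}
Let $P$ be a nonnegative symmetric matrix of rank at least two, and let $(c_l)$ be a basis of the real symmetric matrices $c$ with $c:P=0$. Let $\psi\in C_c^\infty(E)$ be orthogonal to the polynomials of ordinary degree less than $\nu$, and fix $i,j$. Then, for every smooth $f$, we have on $D'$
\begin{equation}\label{eq:rep}
S_A^\psi(X_i^AX_j^Af)=\sum_lS_A^{\omega_l}(c_l:H^Af)+\kappa(A)\sum_kS_A^{\varrho_k}(X_k^Af).
\end{equation}
Here the functions $\omega_l(\xi)$ have zero mean and do not depend on $x$ or $A$. The functions $\varrho_k(x,\xi)$ are bounded in $C^1$ uniformly in $A$, and
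\begin{equation}\label{eq:cancel}
\Big|\int\varrho_k(x,\xi)\,d\xi\Big|\lesssim\kappa(A).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{The identity in the group.}
Since $P$ has rank at least two, the vectors $w\in\C^m$ with $P(w,w)=0$ span $\C^m$. For each of them, $\hX_w^2$ is a complex combination of the operators $c_l:\widehat H$, where $\widehat H$ is the symmetrized Hessian of $\hX$. We apply Lemma~\ref{lem:alg} and take real parts. It follows that every word in the $\hX_k$ of length at least $\nu+2$ has the form $\sum_lD_l(c_l:\widehat H)$, with $D_l$ left invariant and homogeneous of positive degree.

The moment conditions allow us to write $\psi=\sum_{|\beta|=\nu}\partial^\beta\psi_\beta$, with $\psi_\beta\in C_c^\infty(\hB(1/2))$. By homogeneity, each $\partial^\beta$ is a combination, with polynomial coefficients, of words of length at least $\nu$. Two integrations by parts then give, for every smooth function $G$ on $\g$,
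\begin{equation}\label{eq:group}
\int(\hX_i\hX_jG)\,\psi=\sum_l\int(c_l:\widehat HG)\,\omega_l .
\end{equation}
Each $\omega_l$ is a sum of terms $D_l^*\psi'$ with $\psi'\in C_c^\infty(\hB(1/2))$, so it has zero mean.

\textbf{Step 2.} \emph{Passage to the rescaled frame.}
We apply \eqref{eq:group} to $G=f\circ F_{x,A}$, and we replace $\hX$ by $X^{x,A}$ on both sides. By Theorem~\ref{th:approx}, the errors are given by differential operators without a term of order zero. Their coefficients are $O(\kappa(A))$, with all derivatives in $(x,\xi)$. After reducing $\kappa_0$, the brackets of $X^{x,A}$ of length at most $s$ span $\g$ uniformly. Hence these operators can be written as $\kappa(A)\sum_kD_k'X_k^{x,A}$, where the coefficients of $D_k'$ are smooth and uniformly bounded with all their derivatives. Integrating $D_k'$ by parts gives \eqref{eq:rep}.

\textbf{Step 3.} \emph{Cancellation in the error term.}
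Fix $x$ and $k$. We choose a linear function $f$, in the coordinates of $M$, such that $X^Af(x)$ is the $k$-th coordinate vector and $|Df|\lesssim\|A^{-1}\|$. The set $B_A(x,1)$ has Euclidean diameter $O(\|A\|)$. On this set, the oscillation of $X^Af$ is $O(\|A\|^2\|A^{-1}\|)$, and that of the second derivatives $X^AX^Af$ is $O(\|A\|^3\|A^{-1}\|)$. Since $\psi$ and $\omega_l$ have zero mean, \eqref{eq:rep} yields
\[
\kappa(A)\Big|\int\varrho_k(x,\xi)\,d\xi\Big|\lesssim\|A\|^3\|A^{-1}\|+\kappa(A)\|A\|^2\|A^{-1}\|.
\]
By \eqref{eq:kappa}, the right-hand side is $O(\kappa(A)^2)$.
\end{proof}

\begin{corollary}\label{cor:rep}
Let $P$ be as in Proposition~\ref{prop:rep}. For a smooth $f$, let $w$ be either $\tr H^Af$ or a fixed entry of $Z^Af$. Then on $D$
\begin{equation}\label{eq:tele}
S_{t_JA}w-S_Aw=\sum_{j<J}\Big(T_j(H^Af)+T_j'\big(\kappa(A)X^Af\big)\Big)\qquad\text{for all }J\ge0.
\end{equation}
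The operators $T_j$ and $T_j'$ act on matrix and on vector valued functions. Their components are standard sequences for $(d_A,\m_A)$, with constants independent of $A$. Moreover, $T_j(gP)=0$ for every scalar function $g$.
\end{corollary}

\begin{proof}
We have $S_{t_{j+1}A}-S_{t_jA}=S^\psi_{t_jA}$, where $\psi=2^Q\ph\circ\delta_2-\ph$. We apply \eqref{eq:rep} to $t_jA$ and divide by $t_j^2$, observing that $\kappa(tA)X^{tA}=t^2\kappa(A)X^A$. The resulting sequences are standard by Lemma~\ref{lem:kernel}, by \eqref{eq:cancel}, and because $\kappa(t_jA)\le t_j$. The last claim follows from $c_l:P=0$.
\end{proof}

\section{Concentration of the horizontal Hessian}\label{sec:conc}

In this section $u$ is smooth near $\overline D$ and $Hu\ge0$. We fix $L>0$ such that $|Xu|\le L$ on $D$.

\begin{definition}
The pair $(q,A)$ is \emph{admissible} if $\kappa(A)\le\kappa_0$ and $B_A(q,20)\subset D$. For such a pair we set
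\[
\cN(q,A)=\fint_{B_A(q,4)}\tr H^Au+\kappa(A)\|A\|L .
\]
For a nonnegative symmetric matrix $P$, its \emph{defect from rank one} is
\[
\sigma(P)=\min_{|e|=1}\big(\tr P-P(e,e)\big).
\]
\end{definition}

When an admissible pair is fixed, we omit $A$ from $B_A$, $d_A$ and $\m_A$, and we write $H=H^Au$ and $h=\tr H$. Notice that $|H|\le h$.

\subsection{Hessians with a fixed direction}
We first prove that the Hessian cannot concentrate while it keeps a direction of rank at least two.

\begin{proposition}\label{prop:ell}
For every $\ep\in(0,1)$ there exists $\eta>0$ with the following property. Let $(q,A)$ be admissible, with $\int_{B(q,5)}h\,d\m\le1$ and $\kappa(A)\|A\|L\le1$. Let $P\ge0$ satisfy $\tr P=1$ and $\sigma(P)\ge\ep$. Let $I_i\subset B(q,5)$ be disjoint Borel sets with $I_i\subset B(z_i,\rho_i)$, $z_i\in I_i$ and $\sum\rho_i^Q\le\eta$. Assume that
\[
H=hP+g+b\quad\text{on }B(q,4),\qquad b=\sum_ib_i ,
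\]
where $g$ and $b$ are bounded, $\|g\|_1\le\eta$, $\|b\|_1\le2$, and each $b_i$ has zero mean and vanishes outside $I_i$. Then
\[
\int_{B(q,2)\cap\bigcup I_i}h\,d\m\le\ep .
\]
\end{proposition}

\begin{proof}
It suffices to find $\eta$ for a fixed $P$. Indeed, for $|P'-P|\le\eta/2$ the term $h(P'-P)$ can be added to $g$, so $\eta/2$ works for $P'$. The set of matrices under consideration is compact.

We let $J\to\infty$ in \eqref{eq:tele}, with $w=h$. On $B(q,3)$ we obtain
\[
h=h_0+T(g+b),\qquad h_0=S_Ah+T'\big(\kappa(A)\mathbf 1_{B(q,4)}X^Au\big),
\]
and $\|h_0\|_{L^2(B(q,3))}\lesssim1$. Set $\lambda=\eta^{-1/(2Q)}$ and
\[
Y=\{|Tg|>\sqrt\eta\}\cup\bigcup_iB(z_i,\lambda\rho_i).
\]
Proposition~\ref{prop:CZ}(i) gives $\m(Y)\lesssim\sqrt\eta+\lambda^Q\eta\lesssim\sqrt\eta$.

Let $0\le\chi\le1$ be a $1$-Lipschitz function, equal to one on $B(q,2)$ and to zero outside $B(q,3)$. Then
\[
\int_Y\chi h\,d\m=\int_Y\chi h_0\,d\m+\int(g+b):T^*\chi\,d\m-\int_{Y^c}\chi\,T(g+b)\,d\m .
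\]
The first term is $O(\eta^{1/4})$. The second is $O(\eta+\eta^{1/(2Q)})$, by Proposition~\ref{prop:CZ}(iii), since $b_i$ has zero mean and $\rho_i\le\eta^{1/Q}$. The third is $O(\sqrt\eta+1/\lambda)$, by the definition of $Y$ and Proposition~\ref{prop:CZ}(ii). As $h\ge0$ and $\bigcup I_i\subset Y$, the claim follows for small $\eta$.
\end{proof}

\subsection{Stopping balls}\label{ss:stop}
We fix an admissible pair with $\cN(q,A)\le1$. The measure $\mu=h\mathbf 1_{B(q,4)}\m$ has total mass $O(1)$, and $\kappa(A)|X^Au|\le1$. Let $C_0$ be the constant of the adjacent dyadic systems of $(B(q,4),d)$. It can be chosen independently of $(q,A)$, by Theorem~\ref{th:approx}.

For $x\in B(q,2)$ we define
\[
\Gamma(x)=\cM(h\mathbf 1_{B(q,4)})(x)+\sup\big|(S_{t_JA}-S_A)Z^Au(y)\big|.
\]
The supremum is taken over $J\ge0$ and $y\in B(q,2)$ with $d(x,y)<(4C_0+3)t_J$. Let $\Lambda$ be large, and for $k\ge1$ set
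\[
\Omega_k=\{x\in B(q,2):\Gamma(x)>\Lambda^k\}.
\]
These sets are open and decreasing. Corollary~\ref{cor:rep}, applied with the identity matrix, and Proposition~\ref{prop:CZ}(i) show that
\begin{equation}\label{eq:weak}
\m(\Omega_k)\lesssim\Lambda^{-k}.
\end{equation}
Letting $J\to\infty$ in the definition of $\Gamma$, we also get
\begin{equation}\label{eq:goodset}
|Z^Au-S_AZ^Au|\le\Lambda^k\qquad\text{on }B(q,2)\setminus\Omega_k .
\end{equation}

To each $x\in\Omega_k\cap B(q,1)$ we assign the radius $r\in\{t_J:J\ge0\}$ such that
\[
2C_0r\le\dist(x,M\setminus\Omega_k)<4C_0r .
\]
By Vitali's lemma, we find a countable family $\cW_k$ of these balls $B=B(x_B,r_B)$ that covers $\Omega_k\cap B(q,1)$ and such that the balls $\frac15B$ are disjoint. If two balls $5B$ meet, their radii are comparable. Hence the balls $5B$ have bounded overlap, and \eqref{eq:weak} gives
\begin{equation}\label{eq:W1}
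C_0B\subset\Omega_k,\qquad \sum_{B\in\cW_k}r_B^Q\lesssim\Lambda^{-k}.
\end{equation}
In particular $r_B\lesssim\Lambda^{-1/Q}$. For large $\Lambda$, the ball $4C_0B$ is contained in $B(q,2)$ and has a point where $\Gamma\le\Lambda^k$. Therefore
\begin{equation}\label{eq:W2}
\mu(16B)\le C_1\Lambda^kr_B^Q,\qquad |(S_{r_BA}-S_A)Z^Au|\le\Lambda^k\quad\text{on }2B,
\end{equation}
with $C_1\ge1$. None of these constants depends on $u$, $(q,A)$, $k$ or $\Lambda$.

\begin{theorem}[Rank-one structure of the stopping balls]\label{th:conc}
For every $\ep\in(0,1)$ there exist $k_0$ and $\Lambda_0$, independent of $u$ and of $(q,A)$, such that for each $\Lambda\ge\Lambda_0$ some $k\le k_0+1$ satisfies
\[
\sum_{B\in\cW_k}\sigma\Big(\int_{5B}H\,d\m\Big)\le C\ep .
\]
The constant $C$ does not depend on $\ep$ or $\Lambda$.
\end{theorem}

\begin{proof}
Let $\eta\in(0,\ep)$ be a small number, to be chosen in terms of $\ep$. We write $H=h\theta$, where $\theta\ge0$ and $\tr\theta=1$.

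\textbf{Step 1.} \emph{Choice of the level.}
For each dyadic system $\tau$, we call \emph{$k$-atoms} its maximal cubes contained in $\Omega_k$. They form a partition of $\Omega_k$. Let $\cF_k^\tau$ be the $\sigma$-algebra on $B(q,4)$ generated by the $k$-atoms and by the Borel sets disjoint from $\Omega_k$. These $\sigma$-algebras increase with $k$.

Let $\theta_k^\tau$ be the conditional expectation of $\theta$ given $\cF_k^\tau$, with respect to $\mu$. On $\mu$-null atoms we take any nonnegative matrix of trace one. The differences $\theta_{k+1}^\tau-\theta_k^\tau$ are orthogonal in $L^2(\mu)$, and $|\theta|\le1$. Hence there exists $k\le k_0$ such that
\begin{equation}\label{eq:pigeon}
\sum_\tau\int|\theta^\tau_{k+1}-\theta^\tau_k|\,d\mu\lesssim k_0^{-1/2}.
\end{equation}
We will prove the claim for the level $k+1$.

For $B\in\cW_k$, the ball $5B$ lies in a cube of some system $\tau=\tau(B)$ which is contained in $C_0B\subset\Omega_k$. Thus $\theta_k^\tau$ equals a constant matrix $P_B$ on $5B$. We call $B$ \emph{good} if
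\begin{equation}\label{eq:good}
\int_{5B}|\theta^\tau_{k+1}-P_B|\,d\mu\le\eta\Lambda^kr_B^Q\qquad\text{and}\qquad \m(5B\cap\Omega_{k+1})\le\eta r_B^Q .
\end{equation}
Otherwise we call it \emph{bad}. By \eqref{eq:pigeon}, \eqref{eq:weak} and bounded overlap,
\begin{equation}\label{eq:bad}
\Lambda^k\sum_{B\text{ bad}}r_B^Q\lesssim\frac1{\eta\sqrt{k_0}}+\frac1{\eta\Lambda}\le2\ep ,
\end{equation}
provided that $k_0$ and $\Lambda_0$ are large in terms of $\eta$ and $\ep$.

\textbf{Step 2.} \emph{If $B$ is good, there exists a unit vector $e$ such that}
\begin{equation}\label{eq:goodball}
\int_{2B\cap\Omega_{k+1}}\big(h-H(e,e)\big)\,d\m\lesssim\ep\Lambda^kr_B^Q .
\end{equation}

Let $I_i$ be the $(k+1)$-atoms of the system $\tau(B)$ that meet $4B$. They cover $4B\cap\Omega_{k+1}$. For small $\eta$ they have diameter less than $r_B$. Otherwise, one of them would contain a subcube of size comparable to $r_B$ lying in $5B$, against \eqref{eq:good}. Hence $I_i\subset5B\cap\Omega_{k+1}$, and $I_i$ lies in a ball centered at one of its points, with radius $\rho_i$ satisfying $\sum\rho_i^Q\lesssim\eta r_B^Q$.

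Suppose that $\sigma(P_B)<\ep$, and let $e$ attain the minimum defining $\sigma(P_B)$. The left-hand side of \eqref{eq:goodball} is at most
\[
\sum_i\int_{I_i}\big(1-\theta(e,e)\big)\,d\mu=\sum_i\int_{I_i}\big(1-\theta^\tau_{k+1}(e,e)\big)\,d\mu\le\ep\mu(5B)+\eta\Lambda^kr_B^Q ,
\]
and \eqref{eq:goodball} follows from \eqref{eq:W2}.

Suppose now that $\sigma(P_B)\ge\ep$. On $4B$ we have
\[
H=hP_B+h(\theta^\tau_{k+1}-P_B)\mathbf 1_{4B}+\sum_ih(\theta-\theta^\tau_{k+1})\mathbf 1_{I_i},
\]
and each term of the last sum has zero mean. We apply Proposition~\ref{prop:ell} to the admissible pair $(x_B,r_BA)$ and to the function $u/(C_1\Lambda^kr_B^2)$. Recall that $H^{rA}=r^2H^A$ and $\m_{rA}=r^{-Q}\m_A$. If $\eta$ is small in terms of $\ep$, the hypotheses hold by \eqref{eq:W2} and \eqref{eq:good}. We obtain
\[
\mu(2B\cap\Omega_{k+1})\le C_1\ep\Lambda^kr_B^Q ,
\]
so \eqref{eq:goodball} holds for every $e$.

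\textbf{Step 3.} \emph{Summation.}
We assign each $B'\in\cW_{k+1}$ to one ball $B\in\cW_k$ that contains its center. Since $\Omega_{k+1}\subset\Omega_k$, the definition of the radii gives $r_{B'}\le3r_B$. Thus $5B'\subset16B$. As $\sigma(P)\le\tr P$ and the balls $5B'$ have bounded overlap, those assigned to $B$ contribute at most $C\mu(16B)$ to the sum. By \eqref{eq:W2} and \eqref{eq:bad}, the total contribution of the bad balls is $O(\ep)$.

Let $B$ be good. The ball with center $x_{B'}$ and radius $\min\{r_{B'},r_B\}$ lies in $5B\cap\Omega_{k+1}$. For small $\eta$, condition \eqref{eq:good} then forces $r_{B'}\le r_B/5$, so that $5B'\subset2B\cap\Omega_{k+1}$. With $e$ as in Step 2, we have
\[
\sigma\Big(\int_{5B'}H\,d\m\Big)\le\int_{5B'}\big(h-H(e,e)\big)\,d\m .
\]
By bounded overlap and \eqref{eq:goodball}, the balls assigned to $B$ contribute $O(\ep\Lambda^kr_B^Q)$. Summing over $B$ and using \eqref{eq:W1}, we conclude the proof.
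\end{proof}

\section{Integrability of the commutators and second order blow-up}

\subsection{The a priori estimate}\label{ss:apriori}
We keep the assumptions of Section~\ref{sec:conc}. For $p\in(1,2]$ and an admissible pair we set
\[
\cE(q,A)=\fint_{B_A(q,1)}|Z^Au-S_AZ^Au|^p .
\]

\begin{theorem}\label{th:apriori}
There exist $p>1$ and $C>0$, independent of $u$ and $L$, such that $\cE(q,A)\le C\,\cN(q,A)^p$ for every admissible pair.
\end{theorem}

\begin{proof}
Let $K$ be the supremum of $\cE/\cN^p$ over all admissible pairs. It is finite. Indeed, $u$ is smooth, so $|Z^Au|\le C_u\|A\|^2$, whereas $\cN(q,A)\ge L\|A\|^2$ by \eqref{eq:kappa}. We will show that $K\le C+K/2$.

Fix an admissible pair. Multiplying $u$ and $L$ by a constant, we may assume that $\cN(q,A)=1$. Let $a\in(0,1)$ be small. We apply Theorem~\ref{th:conc} with $\ep=a^2$. We take $\Lambda\ge\max\{\Lambda_0,a^{-s-2}\}$, so large that all stopping balls have radius $r_B\le a^s/20$. Let $k\le k_0+1$ be the resulting level. Below, $C_a$ denotes constants that depend on $a$, while the implicit constants do not.

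\textbf{Step 1.} \emph{Thin balls.}
Fix $B\in\cW_k$ and write $r=r_B$. Let $e$ attain the minimum defining $\sigma(\int_{5B}H\,d\m)$. Choose $O\in O(m)$ with first column $e$, and set
\[
\Delta=\operatorname{diag}(a,1,\dots,1),\qquad A_B=rAO\Delta .
\]
Then $\kappa(A_B)\le ra^{-s}\kappa(A)\le\kappa_0$ and $B_{A_B}(y,t)\subset B_A(y,rt)$. Hence $(y,A_B)$ is admissible for every $y\in B$.

Let $\{y_i\}$ be a maximal subset of $B$ that is $1$-separated for $d_{A_B}$. The balls $B_i=B_{A_B}(y_i,1)$ cover $B$ and lie in $2B$. The balls $4B_i=B_{A_B}(y_i,4)$ lie in $5B$. By Theorem~\ref{th:approx}, their overlap is bounded \emph{independently of $a$}.

\textbf{Step 2.} \emph{Comparison of the averages.}
We write
\begin{multline*}
Z^Au-S_AZ^Au=(Z^Au-S_{A_B}Z^Au)\\
+(S_{A_B}-S_{rA})Z^Au+(S_{rA}-S_A)Z^Au .
\end{multline*}
On $2B$ the last term is bounded by $\Lambda^k$, by \eqref{eq:W2}. Moreover,
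\[
S_{A_B}-S_{rA}=S^\psi_{rAO},\qquad \psi=|\det\Phi_\Delta|^{-1}\,\ph\circ\Phi_\Delta^{-1}-\ph .
\]
The function $\psi$ satisfies the hypotheses of Proposition~\ref{prop:rep} and depends only on $a$. We apply that proposition to $rAO$, with $P$ the identity matrix, and divide by $r^2$. By \eqref{eq:W2}, the middle term is bounded by $C_a\Lambda^k$ on $2B$.

\textbf{Step 3.} \emph{The gain on the thin balls.}
We have $Z^{A_B}u=r^2\Delta O^T(Z^Au)O\Delta$. An antisymmetric matrix has zero diagonal, so conjugation by $\Delta$ multiplies each of its nonzero entries by $a$ or by $1$. It follows that
\[
|Z^Au-S_{A_B}Z^Au|\le\frac1{r^2a}\,|Z^{A_B}u-S_{A_B}Z^{A_B}u| .
\]
By the definition of $K$,
\begin{equation}\label{eq:useK}
\int_{B_i}|Z^Au-S_{A_B}Z^Au|^p\,d\m\le K\,\m(B_i)\,n_i^p,\qquad n_i=\frac{\cN(y_i,A_B)}{r^2a}.
\end{equation}
On the other hand,
\[
\tr H^{A_B}u=r^2\big(a^2H(e,e)+h-H(e,e)\big),\qquad \kappa(A_B)\|A_B\|L\le r^2a^{-s}.
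\]
Therefore
\[
n_i\le\fint_{4B_i}\Big(ah+\frac{h-H(e,e)}a\Big)+a^{-s-1}.
\]
Since $\m(B_i)\ge r^Q/C_a$, estimate \eqref{eq:W2} gives $n_i\le C_a\Lambda^k$. The bounded overlap of the balls $4B_i$ gives
\[
\sum_i\m(B_i)\,n_i\lesssim a\,\mu(5B)+\frac1a\,\sigma\Big(\int_{5B}H\,d\m\Big)+a^{-s-1}r^Q .
\]
We sum over $B\in\cW_k$. By Theorem~\ref{th:conc} and \eqref{eq:W1},
\begin{equation}\label{eq:gain}
\sum_{B\in\cW_k}\sum_i\m(B_i)\,n_i\lesssim a+\frac\ep a+\frac{a^{-s-1}}\Lambda\le3a .
\end{equation}

\textbf{Step 4.} \emph{Choice of the constants.}
We use \eqref{eq:goodset} outside $\Omega_k$, and Step 2 with \eqref{eq:useK} and \eqref{eq:gain} inside $\Omega_k$. We obtain
\[
\cE(q,A)\le C_a\Lambda^{2(k_0+1)}+C_2\,a\,\big(C_a\Lambda^{k_0+1}\big)^{p-1}K ,
\]
where $C_2\ge1$ does not depend on $a$ or on $p\in(1,2]$. We choose $a=1/(4C_2)$, which determines $k_0$ and $\Lambda$. We then choose $p>1$ such that $(C_a\Lambda^{k_0+1})^{p-1}\le2$. Taking the supremum over the admissible pairs, we get $K\le C+K/2$.
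\end{proof}

\subsection{Nonsmooth convex functions}
We return to a general H\"ormander system on $\Omega$.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By compactness, it suffices to prove the estimate near each point. We lift the vector fields as in Theorem~\ref{th:RS}(i). The function $\tilde u(x,t)=u(x)$ is convex for the lifted fields, and $[\widetilde X_i,\widetilde X_j]\tilde u$ is the lift of $[X_i,X_j]u$. We may therefore assume that $\bX$ is free. We work near a point $o$, and we normalize $u$ so that $|u|\le1$ on a fixed neighborhood of $o$. By Theorem~\ref{th:MS}, $|Xu|\le C$ on a smaller one.

Let $J_\eta$ be a Euclidean mollifier, and let $V=X_v$ with $|v|=1$. The commutators $[V,J_\eta]$ and $[V,[V,J_\eta]]$ are locally bounded on $L^\infty$, uniformly in $\eta$ and $v$. Indeed, kernels of the form $\eta^{-\dim M}k(x,(x-y)/\eta,\eta)$, with $k$ smooth and compactly supported in its second argument, form a class that is stable under commutation with $V$. We have
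\begin{align*}
VJ_\eta u&=J_\eta Vu+[V,J_\eta]u,\\
V^2J_\eta u&=J_\eta V^2u+2[V,J_\eta]Vu+[V,[V,J_\eta]]u .
\end{align*}
Since $V^2u\ge0$, it follows that $|XJ_\eta u|\le C$ and $HJ_\eta u\ge-CI$ near $o$.

Let $\pi_1$ be the projection of $\g$ onto $V_1$, and set
\begin{equation}\label{eq:Psi}
\Psi_o=|\pi_1\circ\Theta_o|^2 .
\end{equation}
Then $X_v^2\Psi_o(o)=2|v|^2$, so $H\Psi_o\ge I$ near the closure of a small neighborhood $D$ of $o$. The functions $u_\eta=J_\eta u+C\Psi_o$ are smooth and convex there, and $u_\eta$ and $Xu_\eta$ are uniformly bounded.

Fix $t>0$ such that $(o,tI)$ is admissible. Integrating by parts against a fixed cutoff, we see that $\cN(o,tI)$, computed for $u_\eta$, is bounded uniformly in $\eta$. Another integration by parts shows the same for $S_{tI}Zu_\eta$. By Theorem~\ref{th:apriori}, $Zu_\eta$ is bounded in $L^p(B(o,t))$. Since $u_\eta\to u+C\Psi_o$ uniformly, we conclude that $\|Zu\|_{L^p(B(o,t))}\le C$. Finally, $X_iX_ju=(Hu)_{ij}+\frac12(Zu)_{ij}$ is a measure.
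\end{proof}

\subsection{Second order blow-up}
At singular points of the structure, the operators $X_i$ and $X_iX_j$ may satisfy additional linear relations. The next lemma shows that almost everywhere the derivatives of $u$ respect them.

\begin{lemma}\label{lem:jet}
Let $u$ and $a_{ij}$ be as in Theorem~\ref{th:alex}. For almost every $x$ there exists a polynomial $\Pi_x$, of ordinary degree at most two, such that $X_i\Pi_x(x)=X_iu(x)$ and $X_iX_j\Pi_x(x)=a_{ij}(x)$.
\end{lemma}

\begin{proof}
Consider the linear map $\mathcal J_y\Pi=(X_i\Pi(y),X_iX_j\Pi(y))_{i,j}$ on the polynomials of degree at most two. It depends smoothly on $y$. Almost every $x$ is a Euclidean density point of the set $\Sigma$ where $\mathcal J_y$ has the same rank as $\mathcal J_x$. We may also assume that $x$ is a Euclidean Lebesgue point of $X_iu$ and $a_{ij}$, and that the singular parts of $X_iX_ju$ have zero density at $x$.

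Let $\lambda_0$ be orthogonal to the range of $\mathcal J_x$. Choose polynomials whose images form a basis of this range. Let $\lambda(y)$ be the projection of $\lambda_0$ onto the orthogonal complement of their images under $\mathcal J_y$. Then $\lambda$ is smooth near $x$, and $\lambda(x)=\lambda_0$. For $y\in\Sigma$ near $x$, the vector $\lambda(y)$ is orthogonal to the range of $\mathcal J_y$.

It follows that the coefficients of the differential operator
\[
\mathcal D=\sum\lambda_iX_i+\sum\lambda_{ij}X_iX_j
\]
vanish on $\Sigma$ near $x$. As $x$ is a density point of $\Sigma$, they vanish to infinite order at $x$. Let $\zeta_r$ be a Euclidean approximate identity centered at $x$. Then $\langle\mathcal Du,\zeta_r\rangle=\int u\,\mathcal D^*\zeta_r\to0$. By the choice of $x$, this limit also equals $\lambda_0\cdot(X_iu(x),a_{ij}(x))_{i,j}$. Hence $(X_iu(x),a_{ij}(x))_{i,j}$ belongs to the range of $\mathcal J_x$.
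\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alex}]
We lift the vector fields locally, and we mark the lifted objects with a tilde. The measures $\widetilde X_i\widetilde X_j\tilde u$ are the products of $X_iX_ju$ with $dt$. We apply the differentiation theorem for doubling measures to the lifted balls, together with Fubini's theorem. For almost every $x$ we find a point $z=(x,t)$ that is a Lebesgue point of the lifts of $X_iu$ and $a_{ij}$, and at which the singular parts have zero density.

Let $\Pi_x$ be given by Lemma~\ref{lem:jet}, with its constant term chosen so that $\Pi_x(x)=u(x)$. Set $w=\tilde u-\widetilde\Pi_x$ and $B_r=\widetilde B(z,r)$. Then $w$ and $\widetilde X_jw$ have Lebesgue value zero at $z$, and
\[
|\widetilde X_i\widetilde X_jw|(B_r)=o(r^Q).
\]
We apply \eqref{eq:poinc} to $\widetilde X_jw$ on the balls $B_{2^{-k}r}$ and sum over $k$. We then do the same for $w$. This gives
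\begin{equation}\label{eq:L1}
\fint_{B_r}|\widetilde Xw|=o(r),\qquad \fint_{B_r}|w|=o(r^2).
\end{equation}

Let $\Psi_z$ be as in \eqref{eq:Psi}. On $B_r$ we have $\Psi_z=O(r^2)$ and $\widetilde X\Psi_z=O(r)$. For large $C$, the function $w+C\Psi_z$ is convex near $z$. By Theorem~\ref{th:MS} and \eqref{eq:L1}, its Lipschitz constant on $B_r$ is $O(r)$, and so is that of $w$. For $y\in B_{r/2}$ and $0<\rho<1/2$, we obtain
\[
|w(y)|\le\fint_{\widetilde B(y,\rho r)}|w|+C\rho r^2\le C\rho^{-Q}\fint_{B_r}|w|+C\rho r^2 .
\]
Letting first $r\to0$ and then $\rho\to0$, we get $\sup_{B_r}|w|=o(r^2)$.

Every short horizontal curve issuing from $x$ lifts to a horizontal curve issuing from $z$ with the same controls. Hence the projection of $B_r$ contains $B(x,r)$ for small $r$. We conclude that $\sup_{B(x,r)}|u-\Pi_x|=o(r^2)$.
\end{proof}

\end{document}
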